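\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hg}{\hat{\mathfrak{g}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\iw}{\mathfrak{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bD}{\mathbf{D}}
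\newcommand{\Gd}{\check{G}}
\newcommand{\Cat}{\text{-}\mathrm{Cat}}
\newcommand{\KM}{\mathrm{KM}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Whit}{\mathrm{Whit}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Rep}{\mathrm{Rep}}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conji}{Conjecture}
\renewcommand{\theconji}{\Alph{conji}}
\newtheorem{mainthm}{Main Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{alem}{Lemma}
\renewcommand{\thealem}{A.\arabic{alem}}

\begin{document}

\begin{center}
{\LARGE\bf The kernel vertex algebra and the local\\[1mm] quantum Langlands correspondence in rank one}
\end{center}
\begin{center}
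Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.}
We prove that, at dual irrational levels, the 2-categories of DG categories acted on by the loop groups of $\mathrm{SL}_2$ and $\mathrm{PGL}_2$ are equivalent. The equivalence exchanges Whittaker and Kac--Moody models and preserves spherical objects, with no restriction on ramification. This is the rank one case of the 2-equivalence predicted by Gaitsgory's local quantum geometric Langlands conjecture. The invertible bimodule is a derived category of integrable level one modules over affine $D(2,1;\alpha)$, whose vacuum is the kernel vertex algebra of Creutzig and Gaiotto.

\vspace{8mm}
\begin{center}{\large\bf Introduction}\end{center}
\bigskip

Let $\psi\in\C\setminus\Q$. We record the level $k$ of $\widehat{\mathfrak{sl}}_2$ by the \emph{shifted level} $c=k+2$. Write $V^c_\lambda$ for the Weyl module of highest weight $\lambda$ and $L(\Lambda_0),L(\Lambda_1)$ for the simple integrable modules of level one, and set
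\begin{equation}\label{eq_A}
A_\psi=\bigoplus_{\lambda\geq0}V^{\psi+1}_\lambda\otimes V^{\psi^{-1}+1}_\lambda\otimes L(\Lambda_{\lambda\bmod 2}).
\end{equation}
This is a simple vertex superalgebra. It is the first member of a family predicted by Creutzig and Gaiotto \cite{CG}, who identified it with affine $D(2,1;\alpha)$ at level one (see also \cite{BFST}). Moriwaki \cite{Mo} constructed the family at all irrational levels in types A, B and C.

These algebras were introduced because they should be the kernels of quantum geometric Langlands duality \cite{CG,FGa}. To state the local form of the duality, let $LG\Cat_c$ be the 2-category of DG categories with a strong action of the loop group $LG$ at shifted level $c$. The category $\KM_c$ of smooth $\hg$-modules is an object of it. Every object $C$ has a \emph{Whittaker model} and a \emph{Kac--Moody model},
\[
\Whit(C)=C^{LN,\theta},\qquad \KM(C)=\Hom_{LG}(\KM_c,C).
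\]

\begin{conji}[{\cite[Conjecture 3.4, \S\S3.14--3.15]{Ga1}}]
Let $G$ be a reductive group with Langlands dual $\Gd$, and let $c$ be irrational. There is an equivalence $\LL:LG\Cat_c\to L\Gd\Cat_{-1/c}$ together with natural equivalences
\begin{equation}\label{eq_comp}
\begin{gathered}
\Whit(\LL C)\simeq\KM(C),\qquad \KM(\LL C)\simeq\Whit(C),\\
(\LL C)^{\Gd[[t]]}\simeq C^{G[[t]]}.
\end{gathered}
\end{equation}
\end{conji}

For tori, a proof was outlined by Raskin (see \cite[\S1.2]{Ra1}). For non-abelian groups, the consequences for the affine Grassmannian and the affine flag variety, called the fundamental local equivalences, were proved in \cite{Ga2,CDR}. The unramified global correspondence at irrational level was obtained recently in \cite{OA}. These results concern spherical or Iwahori level, whereas Conjecture A involves arbitrary wild ramification. To our knowledge it has not been established for any non-abelian group. We prove:

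\begin{mainthm}
Conjecture A holds for $G=\mathrm{SL}_2$ and $G=\mathrm{PGL}_2$ at every $c\in\C\setminus\Q$.
\end{mainthm}

We do not treat higher rank. Gaitsgory also asks that the first two equivalences in \eqref{eq_comp} respect chiral module structures, and that Iwahori invariants be preserved. We do not prove these further compatibilities.

\begin{center}{0.1. \bf The kernel as a bimodule}\end{center}

The weight one space of $A_\psi$ is a Lie superalgebra $\fd\cong D(2,1;\alpha)$ with even part $\mathfrak{sl}_2^{\oplus3}$. So three loop groups act on the derived category of smooth $\hat\fd$-modules. Let $\cM$ be the category of invariants for the third, which acts at level one. The second copy of $L\mathrm{SL}_2$ acts on $\cM$. The first and third copies together give an action of $L\mathrm{PGL}_2$, as prescribed in \cite[\S8]{FGa}. After an integral twist, their shifted levels are $\psi^{-1}$ and $\psi$. Main Theorem A follows from:

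\begin{mainthm}
For every $\psi\in\C\setminus\Q$, the 2-functor
\[
\LL=\cM\otimes_{L\mathrm{SL}_2}-\;:\;L\mathrm{SL}_2\Cat_{-1/\psi}\longrightarrow L\mathrm{PGL}_2\Cat_\psi
\]
is an equivalence and satisfies \eqref{eq_comp}.
\end{mainthm}

As applications, we identify affine Harish-Chandra bimodules for either group with bi-Whittaker D-modules on the dual loop group. We also show that Virasoro modules form an invertible bimodule between the two bi-Whittaker categories.

\begin{center}{0.2. \bf Two models and the coset construction}\end{center}

The proof has three parts. First, we show that the Whittaker model of $\cM$ on either side is the Kac--Moody category of the other side (Theorem \ref{thm_whit}). Stoyanovsky suggested that a kernel should have this property \cite{St}.

Invertibility needs the Kac--Moody models of $\cM$ as well. By the first part, the Whittaker model of such a Kac--Moody model is the category of equivariant functors $\KM_{\psi+1}\to\KM_\psi$. In the second part we show that the Goddard--Kent--Olive construction \cite{GKO} identifies this category with two copies of the category of Virasoro modules (Theorem \ref{thm_coset}).

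Third, at irrational level each kind of model detects equivalences (Theorem \ref{thm_detect}). The Whittaker version determines the Kac--Moody models of $\cM$, and the Kac--Moody version then gives invertibility.

In the first two parts we compare compact objects that pro-corepresent a forgetful functor, as in Raskin's affine Skryabin theorem \cite{Ra2}. The third part follows the ideas of \cite{BGO,Ra3,Ya}.

\medskip
Section \ref{sec_pre} collects the background on loop group actions. Section \ref{sec_models} proves the detection theorem and the coset equivalence. Section \ref{sec_con} constructs $\cM$, proves Main Theorem B and gives the applications. The Appendix contains the analysis of types used in Section \ref{sec_models}.

\section{Preliminary}\label{sec_pre}

\subsection{Notations}
The following symbols are used throughout.
\begin{itemize}
\item[] $G=\mathrm{SL}_2$ has center $Z$, torus $T$ and root subgroups $N,N^-$, and $\Gd=\mathrm{PGL}_2$.
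\item[] $\g=\langle e,h,f\rangle$ has positive root $\alpha$. We put $x_n=xt^n$, $x(z)=\sum x_nz^{-n-1}$ and $\cO=\C[[t]]$.
\item[] $P_1=G(\cO)$ contains the Iwahori subgroup $I$ and its pro-unipotent radical $I^0$, with Lie algebras $\iw,\iw^0$.
\item[] $K_m$ is the congruence subgroup with Lie algebra $\fk_m=t^m\g[[t]]$.
\item[] $\Pi\in L\Gd$ normalizes $I$ and exchanges the two simple affine roots. We put $P_0=\Pi P_1\Pi^{-1}$ and $\fk_m'=\Pi\fk_m\Pi^{-1}$.
\item[] $\V(\fk)=\Ind_\fk^{\hg}\C$.
\item[] $H=T(1+t\cO)\ltimes N(t^{-1}\cO)$, and $\theta$ is its character dual to $e_{-1}$.
\item[] $\Gamma$ is $LG$ or the neutral component $LG/Z$ of $L\Gd$. Subgroups of $LG$ and their images in $\Gamma$ have the same name.
\end{itemize}
Unless called abelian, categories are cocomplete DG categories, functors preserve colimits, and $\Hom$ is a complex. A module over a Lie superalgebra means a module over its enveloping algebra. It is not required to be $\Z/2\Z$-graded.

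\subsection{Loop group actions}
An object of $\Gamma\Cat_c$ is a module over the convolution category $\cH$ of twisted D-modules on $\Gamma$ \cite{Be,Ra1}. Twisting by the basic central extension identifies $\Gamma\Cat_c$ with $\Gamma\Cat_{c+1}$. By \cite{Be}, the Whittaker model is $\Whit(C)=C^{H,\theta}$. We write $\Whit'(C)$ for the invariants of the $\Pi$-conjugate pair. We use the following known facts.

\smallskip\noindent
(F1) Let $Q\subset\Gamma$ be a connected group subscheme with a character sheaf $\tau$. The forgetful functor $C^{Q,\tau}\to C$ has a right adjoint $\Av_{Q,\tau}$, and it is fully faithful if $Q$ is pro-unipotent. One has $C=\colim C^{K_m}$. If $x$ and $y$ are equivariant for character sheaves that differ on a common connected subgroup, then $\Hom(x,y)=0$.

\smallskip\noindent
(F2) For an affine algebraic group $J$, the weak invariants $C\mapsto C^{J,w}$ identify weak $J$-categories with $\Rep(J)$-module categories \cite{Ga3}.

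\smallskip\noindent
(F3) The category $\KM_c$ is compactly generated by the $\V(\fk_m)$, and its dual is $\KM_{-c}$. The weak coinvariants of $C\in\Gamma\Cat_c$ satisfy
\[
C_{\Gamma,w}=\KM_{-c}\otimes_\Gamma C=\KM(C),\qquad \Hom_\Gamma(C,\KM_c\otimes E)=\mathrm{Fun}(C_{\Gamma,w},E)
\]
for any category $E$. For any weak $\Gamma$-category $C$, the image of the tautological functor $C^{I,w}\to C_{\Gamma,w}$, $x\mapsto[x]$, generates, and $[x]\simeq[R\Gamma(P_i/I,x)]$. This functor has a continuous right adjoint, compatible with equivariant functors. The resulting monad is convolution with the dualizing complex of $\Gamma/I$, twisted by a line bundle. For a strong action, the $K$-average of the right adjoint is evaluation on $\V(\fk)$, up to a shift and a character. See \cite[\S\S7--9]{Ra1}.

\smallskip\noindent
(F4) At level one, $(\KM_3)^{LG}$ is the category $\Rep(LG)_1$ of representations of the basic extension \cite{Ra1}. Restriction to $I$ or to $P_1$ is fully faithful on it. By the Borel--Weil--Bott theorem \cite{Ku}, it is $\Vect\oplus\Vect$, with generators $L(\Lambda_0)$ and $L(\Lambda_1)$.

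\smallskip\noindent
(F5) Geometric points have values in algebraically closed extensions $\kk$ of $\C$, and we extend scalars without comment. On a smooth variety $Y$, a quasi-coherent complex or a D-module with coefficients in a category vanishes if all its geometric $!$-fibers vanish. With scalar coefficients, if the fibers lie in degrees $\le a$, then its cohomology on $Y$ lies in degrees $\le a+b$, where $b$ depends only on $\dim Y$. Both statements follow from the Cousin filtration. In particular, by Fourier or Mellin transform, if a vector group or $\mathbb G_m$ acts on $C\ne0$, then some nonzero object over some $\kk$ is equivariant for a character sheaf.

\subsection{Derived categories of smooth modules}
Let $\fa$ be a finite-dimensional Lie superalgebra with an invariant form, and let $\mathbf G$ be a connected semisimple group integrating the adjoint action of $\fa_{\bar0}$. Let $\cA^{Q,\tau}$ be the abelian category of smooth $(Q,\tau)$-integrable $\hat\fa$-modules. Write $\widehat D$ for the left completed derived category and set
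\[
\bD(\fa)=\colim_K\widehat D(\cA^K),
\]
where $K$ runs over the pro-unipotent compact open subgroups of $L\mathbf G$.

\begin{lem}\label{lem_action}
\begin{enumerate}
\item The group $L\mathbf G$ acts strongly on $\bD(\fa)$.
\item One has $\bD(\fa)^{Q,\tau}=\colim_K\widehat D(\cA^{QK,\tau})$, over small $K$ normalized by $Q$.
\item An exact continuous functor between such systems of abelian categories extends to their colimits. The extension is equivariant if the functor is compatible with twisting by families of loops.
\end{enumerate}
\end{lem}
\begin{proof}
To give the action is to give, for each point $g$ of $(L\mathbf G/K)_{\mathrm{dR}}$ over a finitely generated algebra $R$ with trivialized twisting, a functor from $K$-equivariant objects to $R$-linear objects, compatibly with base change and multiplication. On abelian categories, take the twist of $R\otimes M$ by a lift of $g$. This is independent of the lift, because $K$ acts on $M$ and an infinitesimal loop acts through its logarithm (compare \cite[\S20]{FG}). These functors are exact and have $R$-flat values.

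Exact continuous functors of Grothendieck categories are the same as t-exact functors of their completed derived categories \cite[Appendix C]{Lu}. So the functors extend, and there are no higher coherences to check. This proves (1) and (3).

By the PBW theorem, induction from any open subalgebra is exact. Hence the equivariant derived category is the derived category of Harish-Chandra modules, by the argument of \cite{BL}. This is (2).
\end{proof}

The natural functor $\KM_c\to\bD(\g)$ is equivariant. On $K$-invariants it is the left completion.

\subsection{Inverting a current}\label{sec_invert}
We recall inverse Hamiltonian reduction \cite{Se,Ad}. Suppose that $\g\subset\fa$, and let $B$ be the universal affine vertex superalgebra of $\fa$. The field $e(z)$ commutes with itself, and its iterated brackets with any current eventually vanish. So we may adjoin $e^{\pm1/2}$ to $B$. Let $\cD$ be the subalgebra generated by $h$ and $e^{\pm1/2}$, and let $B^\flat$ be its commutant. The Stone--von Neumann theorem gives $B[e^{\pm1/2}]=\cD\otimes B^\flat$.

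On an $(H,\theta)$-integrable module $M$, the binomial series in $e(z)-1$ converge. They make $M$ a $B[e^{\pm1/2}]$-module. By Stone--von Neumann again, $M=\K\otimes M^\flat$, where $\K$ is the simple $\cD$-module induced from $\theta$. Thus:

\begin{lem}\label{lem_flat}
The functor $M\mapsto M^\flat$ is an equivalence from $(H,\theta)$-integrable $\hat\fa$-modules to $B^\flat$-modules.
\end{lem}

For $\fa=\g$ at shifted level $c\neq0$, the algebra $B^\flat$ is the Virasoro algebra of central charge $13-6c-6c^{-1}$, and $f-c\,e^{-1}L\in\cD$. We therefore regard $\cW_c=\Whit(\KM_c)$ as the category of Virasoro modules. It is compactly generated by the modules induced from $(HN^-(t^j\cO),\theta)$ for $j\geq2$. By the formula for $f$, such a module corresponds to the Virasoro module $Y_j$ freely generated by a vector killed by all $L_n$ with $n\geq j-1$. The forgetful functor $\cW_c\to\Vect$ is $\colim_j\Hom(Y_j,-)$.

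\section{Whittaker and Kac--Moody models}\label{sec_models}
In this section $c$ and $\psi$ are irrational.

\subsection{Generation}
The following proposition is proved in the Appendix.

\begin{prop}\label{prop_types}
\begin{enumerate}
\item The complex $\End(\V(\fk_m))$ is bounded for every $m\geq1$.
\item The images of the equivariant functors $\KM_c\to\cH$ generate $\cH$.
\end{enumerate}
\end{prop}

On $(\KM_c)^{K_m}$, the functor $\Hom(\V(\fk_m),-)$ is conservative and preserves limits. By (1) it has finite amplitude, since $\V(\fk_m)$ generates the connective part under colimits and extensions. So this category is left complete. The same applies to two copies of $\g$. Hence, at irrational levels,
\begin{equation}\label{eq_complete}
\KM_c=\bD(\g),\qquad \KM_c\otimes\KM_{c'}=\bD(\g\oplus\g).
\end{equation}

\begin{prop}\label{prop_whitgen}
The subcategories $\Whit(\cH)$ and $\Whit'(\cH)$ generate $\cH$ under the action of $\Gamma$.
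\end{prop}
\begin{proof}
Let $C$ be the quotient of $\cH$ by the subcategory they generate. Both Whittaker models of $C$ vanish.

Suppose that $C^{N(t^a\cO)}\neq C^{N(t^{a-1}\cO)}$ for some $a$. By Fourier transform, there is a nonzero object equivariant for a nontrivial character of $N(t^{a-1}\cO)/N(t^a\cO)$. After conjugation by $L\Gd$, we may assume that $a=0$ and that the character is $\theta$. We may also take the object to be $T(1+t^{j+1}\cO)$-equivariant for some $j$. If $j\geq1$, then $h_j$ and $e_{-1-j}$ act on the category of such objects through a Heisenberg group with nontrivial central character. Choose an eigenobject for $h_j$ by (F5) and translate it by $e_{-1-j}$ to make it invariant. Descending on $j$, we obtain a nonzero Whittaker object, which is impossible.

So every object of $C$ is invariant under $LN$, and hence under $LN^-$. Every point of $LG$ therefore fixes every object up to isomorphism. If $C\ne0$, take a nonzero $(T,\lambda)$-equivariant object $x$. The monodromy of $t^hx$ differs from $\lambda$ by $\pm2(c-2)\notin\Q$. So $\Hom(x,t^hx)=0$ by (F1), a contradiction.
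\end{proof}

\subsection{Detecting equivalences}
A functor can be an equivalence on a subcategory and on the quotient without being an equivalence. So the next theorem needs an argument beyond generation.

\begin{thm}\label{thm_detect}
A morphism $\phi:C\to C'$ in $\Gamma\Cat_c$ is an equivalence in each of the following cases:
\begin{enumerate}
\item $\KM(\phi)$ is an equivalence;
\item $\Whit(\phi)$ and $\Whit'(\phi)$ are equivalences.
\end{enumerate}
\end{thm}
\begin{proof}
For an open normal subgroup $K\subset I^0$ of $I$, set $C_K=(C^K)^{I/K,w}$. Call a functor defined naturally in $C$ \emph{admissible} if it has a left adjoint and the adjunction is also natural in $C$. The following \emph{elementary} functors are admissible:
\begin{itemize}
\item tensoring with a character of $I$;
\item the functor $C_K\to C_{K'}$ for $K'\subset K$, whose left adjoint is Lie algebra homology of $\fk/\fk'$, and its right adjoint;
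\item the functor $R\Gamma(P_i/I,-)$ for $K$ normal in $P_i$, since $P_i/I$ is proper.
\end{itemize}

Let $\mathsf P$ be $\KM$ in case (1) and $\Whit\oplus\Whit'$ in case (2). For small $K$ there is an admissible functor $u_K:\mathsf P(C)\to C_K$. In case (1), it is the right adjoint in (F3). In case (2), conjugate each Whittaker subgroup into $I^0$. Then apply $\Av_K$, pass to the underlying weakly equivariant object, and induce to $I/K$. The left adjoints of these three steps are inclusion, Lie algebra homology and restriction. Call an object of $C_K$ \emph{special} if it is obtained from some $u_{K'}(y)$ by a sequence of elementary functors.

We claim that the special objects generate $C_K$. By (F2), the subcategory they generate comes from an $I$-stable subcategory $D_K\subset C^K$. Stability under the second kind of functor shows that $D_K=D^K$, where $D=\colim D_K$. Stability under the third kind shows that $D$ is stable under $P_0$ and $P_1$, hence under $\Gamma$. In case (1), $D$ contains the image of every equivariant functor $\KM_c\to C$, by (F3). In case (2), $D$ contains both Whittaker models. Indeed, the homogeneous space over which we induced is affine, so $\Av_Ky$ is recovered from $u_K(y)$ by a Koszul complex. Every object of $C$ lies in the image of an equivariant functor $\cH\to C$. Propositions \ref{prop_types} and \ref{prop_whitgen} therefore give $D=C$, which proves the claim.

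The 2-functor $C\mapsto C_K$ is corepresented by the weakly $I/K$-equivariant twisted D-modules on $\Gamma/K$. Its universal object is the ring of differential operators on $I/K$, which is compact. By the claim, this object is a retract of a finite extension of special objects. By naturality, so is every object of every $C_K$.

Now suppose that $\mathsf P(\phi)$ is an equivalence. By admissibility, the map $\Hom(x,y)\to\Hom(\phi x,\phi y)$ is an isomorphism for all $x\in C_K$ and all special $y$. Hence it is one for all $y$. The image of $\phi$ contains the special objects of $C'_K$, so $C_K\simeq C'_K$. By (F2) and (F1), $\phi$ is an equivalence.
\end{proof}

\subsection{The coset equivalence}\label{sec_coset}
Let $\cC$ be $\KM_\psi$, regarded as an object of $LG\Cat_{\psi+1}$, and put $\cW=\cW_{\psi^{-1}+1}$. For a $\hg$-module $M$ of shifted level $\psi$, the space $M\otimes L(\Lambda_\epsilon)$ carries commuting actions of $\hg$ and of the coset Virasoro algebra \cite{GKO}. The central charge of the latter is that of $\cW$. If $M$ is $K_m$-integrable, then $L_n$ acts locally nilpotently for $n\geq2m-1$. So Lemma \ref{lem_action} and \eqref{eq_complete} give equivariant functors
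\[
\gamma_\epsilon:\cC\to\KM_{\psi+1}\otimes\cW,\qquad M\mapsto M\otimes L(\Lambda_\epsilon)\qquad(\epsilon=0,1).
\]
By (F3), they correspond to functors $\beta_\epsilon:\cC_{LG,w}\to\cW$. An object of $\cC^{I,w}$ carries an action of the extended Iwahori subgroup at level $-1$, and
\[
\beta_\epsilon[x]=R\Gamma(I,x\otimes L(\Lambda_\epsilon)).
\]

\begin{thm}\label{thm_coset}
The functor $(\beta_0,\beta_1):\cC_{LG,w}\to\cW\oplus\cW$ is an equivalence.
\end{thm}

The action of $Z$ splits $\cC_{LG,w}$ as $\cN_0\oplus\cN_1$, and $\beta_\epsilon$ vanishes on $\cN_{1-\epsilon}$. Conjugation by $\Pi$ exchanges the two summands. So it suffices to treat $\beta=\beta_0$ on $\cN_0$. Set
\[
\fk^{(2m)}=\fk_m,\qquad\fk^{(2m+1)}=t^m\iw,\qquad X_j=[\V(\fk^{(j)})\otimes\C_{-\Lambda_0}]\quad(j\geq2).
\]
Let $s_j$ be the coefficient of $z^{-j-1}$ in the quadratic Casimir $2e(z)f(z)+\frac12h(z)^2$. Modulo $\fk^{(j+1)}$, it is the Casimir element of the commutative algebra $\fk_m/\fk_{m+1}$ if $j=2m+1$, and it is $2e_{m-1}f_m$ if $j=2m$. Right multiplication by this element is an endomorphism of $X_{j+1}$.

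\begin{lem}\label{lem_X}
The $X_j$ are compact generators of $\cN_0$, and there are triangles
\[
X_{j+1}\xrightarrow{s_j}X_{j+1}\to X_j.
\]
\end{lem}
\begin{proof}
For $j=2m+1$, the Springer resolution gives
\[
R\Gamma(P_1/I,\V(t^m\iw))=\V(\fk_{m+1})/s_j.
\]
For $j=2m$, the two branches of $e_{m-1}f_m=0$ give an exact sequence
\[
0\to\V(\fk'_m)\otimes\C_{-\alpha}\xrightarrow{f_m}\V(t^m\iw)/s_j\to\V(\fk_m)\to0.
\]
The module $\V(\fk'_m)$ is weakly $P_0$-equivariant, and $\C_{-\Lambda_0-\alpha}$ defines the line bundle of degree $-1$ on $P_0/I$. So the first term vanishes in $\cN_0$. This gives the triangles.

Fix $m$. Let $E(a)$, $E'(a)$ and $E''(a)$ be the classes of $\V(\fk_m)$, $\V(\fk'_m)$ and $\V(t^{m-1}\iw^0)$, each tensored with $\C_{-\Lambda_0-a\alpha}$. As $m$ and $a\in\Z$ vary, the $E(a)$ are compact generators of $\cN_0$. Multiplication by $e_{m-1}$ and by $f_m$ gives triangles
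\[
E(a-1)\to E(a)\to E''(a),\qquad E'(a+1)\to E'(a)\to E''(a).
\]
The Borel--Weil--Bott theorem for $P_1/I$ and $P_0/I$ gives $E'(1)=0$ and, up to shifts, $E(a)\simeq E(-1-a)$ and $E'(a)\simeq E'(2-a)$.

Suppose that the subcategory generated by $E(0)=X_{2m}$ contains $E(a)$ for $-n-1\le a\le n$ and $E'(a)$ for $1-n\le a\le1+n$. This holds for $n=0$. Then it contains successively $E''(-n)$, $E'(-n)$, $E'(n+2)$, $E''(n+1)$, $E(n+1)$ and $E(-n-2)$. By induction it contains every $E(a)$.
\end{proof}

\begin{lem}\label{lem_Y}
One has $\beta(X_j)\simeq Y_j$, compatibly in $j$.
\end{lem}
\begin{proof}
For any $j\in\Z$, consider
\[
B_j=R\Gamma\bigl(I,\mathrm{Sym}(L\g/\fk^{(j)})\otimes\C_{-\Lambda_0}\otimes L(\Lambda_0)\bigr).
\]
It is a complex of modules over $R_j=\C[s_i:i<j]$, graded by polynomial degree. The two computations that gave the triangles in Lemma \ref{lem_X} apply to the symmetric algebras for all $j$. They show that $B_{j+1}\otimes^L_{R_{j+1}}R_j=B_j$. Letting the index tend to $-\infty$, we get
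\[
B_j\otimes^L_{R_j}\C=R\Gamma(I,\C_{-\Lambda_0}\otimes L(\Lambda_0))=\C.
\]
By the graded Nakayama lemma, $B_j=R_j$. (For even $j$ this is the rank one case of a theorem in \cite{FGT}.)

It follows that $\beta(X_j)$ lies in degree zero, and that its associated graded for the PBW filtration is $R_j$. The symbol of the coset operator $L_n$ is $\frac12(\frac1\psi-\frac1{\psi+1})s_{n+1}$. For $n\geq j-1$, the operator $L_n$ kills the vector $1$, because $R_j$ has no element of the corresponding loop weight in polynomial degree $\le2$. The resulting map $Y_j\to\beta(X_j)$ is an isomorphism on associated graded spaces.
\end{proof}

The case $j=0$ of this computation also shows that the weight two space of the coset algebra $(V^\psi_0\otimes L(\Lambda_0))^I$ is one-dimensional.

\begin{lem}\label{lem_bound}
For fixed $l$, the complexes $\Hom(X_j,X_l)$ with $j\geq l$ are uniformly bounded below.
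\end{lem}
\begin{proof}
Filter the dualizing complex in (F3) by Schubert cells. Then $\Hom(X_j,X_l)$ is built by extensions and filtered colimits from complexes
\[
R\Gamma\bigl(I\cap wIw^{-1},\;C^\bullet(\fk^{(j)},w\V(\fk^{(l)}))\otimes E\bigr),
\]
where $w$ is in the affine Weyl group and $E$ is a character placed in degree $\geq-\ell(w)$. By PBW, the Lie algebra cohomology here begins in degree at least $\dim\fk^{(j)}/(\fk^{(j)}\cap w\fk^{(l)})$. For fixed $j$ and $l$, this number differs from $\ell(w)$ by a bounded amount. So each $\Hom(X_j,X_l)$ is bounded below.

We claim that $s_j$ is locally nilpotent on the cohomology of $\Hom(X_{j+1},X_l)$ for $j\geq l$. It suffices to check this on $H^\bullet(\fk^{(j+1)},w\V(\fk^{(l)}))$. Let $\mathfrak m$ be $\fk_m$ if $j=2m+1$ and $t^{m-1}\iw^0$ if $j=2m$. If the claim fails, (F5) gives a character $\tau$ of $\mathfrak m/\fk^{(j+1)}$ with $s_j(\tau)\neq0$ and $\Hom(\Ind_{\mathfrak m}^{\hg}\tau,w\V(\fk^{(l)}))\neq0$. By (F1), $\tau$ extends to a functional $\xi\,dt$ on $L\g$ that vanishes on $w\fk^{(l)}$. Then $\det\xi$ has a pole of order at most $l$. But $s_j(\tau)\neq0$ says that the order is $j+1$. This proves the claim.

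By the claim and the triangles of Lemma \ref{lem_X}, the complexes $\Hom(X_j,X_l)$ and $\Hom(X_{j+1},X_l)$ begin in the same degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_coset}]
By Lemmas \ref{lem_X} and \ref{lem_Y}, it suffices to show that, for each $l$, the fiber $Z_j$ of $\Hom(X_j,X_l)\to\Hom(Y_j,Y_l)$ vanishes for all $j$.

Let $\Vect(1)$ be $\Vect$ with the weak action of $LG$ twisted by the basic extension. The forgetful functor $\cC\to\Vect(1)$ is weakly equivariant. The category $\Vect(1)_{LG,w}$ is dual to $\Rep(LG)_1$. By (F4), it is therefore $\Vect\oplus\Vect$, and in it
\[
\Hom([\C_{-\Lambda_0}],[E])=R\Gamma(I,E\otimes L(\Lambda_0)).
\]
The objects $\V(\fk^{(j)})$ pro-corepresent the forgetful functor, which commutes with the monad in (F3). Hence $\colim_j\Hom(X_j,X_l)$ is the underlying complex of $\beta(X_l)$, the identification being evaluation on the cyclic vector. The same is true of $\colim_j\Hom(Y_j,Y_l)$. So $\colim Z_j=0$.

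By Lemma \ref{lem_bound}, the $Z_j$ are uniformly bounded below. Suppose that they are not all zero, and let $i$ be the least degree in which some $Z_j$ has cohomology. The triangles $Z_j\to Z_{j+1}\to Z_{j+1}$ show that every map $H^iZ_j\to H^iZ_{j+1}$ is injective. This contradicts $\colim Z_j=0$.
\end{proof}

\section{Constructions}\label{sec_con}

\subsection{The kernel category}\label{sec_kernel}
Let $G_1,G_2,G_3$ be copies of $G$, with standard representations $U_i$. If $\sum k_i^{-1}=0$, there is a Lie superalgebra
\[
\fd=(\g_1\oplus\g_2\oplus\g_3)\oplus(U_1\otimes U_2\otimes U_3)
\]
of type $D(2,1;\alpha)$ with a nondegenerate invariant form of level $k_i$ on $\g_i$. These properties determine it. We take $(k_1,k_2,k_3)=(\psi-1,\psi^{-1}-1,1)$ and define
\[
\cM=\bD(\fd)^{LG_3}.
\]
By \cite{TT}, one has $C^{LG}=C^{P_0}\times_{C^I}C^{P_1}$. So Lemma \ref{lem_action} shows that $\cM^K$ has a left and right complete t-structure for every pro-unipotent compact open $K\subset LG_1\times LG_2$. Its heart consists of the $K$-integrable $\hat\fd$-modules that are integrable for $\hg_3$. The group $LG_1\times LG_2$ acts on $\cM$ at shifted levels $(\psi+1,\psi^{-1}+1)$.

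On a module integrable for the Iwahori subgroup of $LG_3$, the Sugawara operator $L_0$ of $\hg_3$ is locally finite. Taking the generalized weight space of weight $\Lambda_\epsilon$ for the extended Cartan subalgebra is therefore exact. By \eqref{eq_complete}, we obtain t-exact equivariant functors
\[
o_\epsilon:\cM\to\KM_{\psi+1}\otimes\KM_{\psi^{-1}+1}\qquad(\epsilon=0,1).
\]
On the heart, $o_\epsilon$ is the multiplicity space of $L(\Lambda_\epsilon)$.

Let $F$ be the algebra of free fermions on the quadratic space $U_1\otimes U_3$. As a module over $\hg_1\oplus\hg_3$,
\begin{equation}\label{eq_F}
F=L(\Lambda_0)\otimes L(\Lambda_0)\;\oplus\;L(\Lambda_1)\otimes L(\Lambda_1).
\end{equation}
The loop group of $\mathrm{SO}_4=(G_1\times G_3)/\pm1$ acts on $\bD(\fd)$, and it acts projectively on $F$. Twisting by this central extension makes the level on $\g_3$ zero. Hence $L\mathrm{SO}_4/LG_3=L\Gd$ acts on $\cM$ at shifted level $\psi$. Up to the integral twist, this extends the action of $LG_1$. In Main Theorem B we also twist the action of $LG_2$ to shifted level $\psi^{-1}$.

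\subsection{Whittaker models of the kernel}
In this subsection $e,h,f$ and $(H,\theta)$ refer to $G_2$. Let $\fn^\pm\subset\fd$ be the sums of the positive and negative eigenspaces of $h$, and let $\fp=\g_1\oplus\g_3\oplus\C h\oplus\fn^+$. The odd part $\phi^\pm$ of $\fn^\pm$ is a copy of $U_1\otimes U_3$. Its bracket is the quadratic form times $e$ or $f$.

Let $B$ be the universal affine vertex superalgebra of $\fd$. The fields $e^{-1/2}\phi^+$ commute with $\cD$ and generate a copy of $F$. Free fermions decouple, so $B^\flat=F\otimes W$ for some vertex superalgebra $W$. By Lemma \ref{lem_flat}, the $(H,\theta)$-integrable modules are exactly those of the form
\[
M=\K\otimes F\otimes\rho(M),
\]
where $\rho(M)$ is a $W$-module. Subtracting the currents of $F$, we find in $W$ a copy of $\hg_1$ of shifted level $\psi$ and a copy of $\hg_3$ of level zero. In particular, $\rho$ gives a t-exact $LG_1$-equivariant functor from the Whittaker model $\Whit_2(\cM)$ to $\cC$.

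\begin{thm}\label{thm_whit}
The functor $\rho:\Whit_2(\cM)\to\KM_\psi$ is an equivalence of $L\Gd$-categories. It identifies $\Whit_2(o_\epsilon)$ with $\gamma_\epsilon$.
\end{thm}

For $m\geq1$, consider the subalgebra
\[
\fl_m=\mathrm{Lie}\,H+\phi^+[[t]]+\g_3[[t]]+t^m\g_1[[t]]+t^m\phi^-[[t]]+t^{2m}f[[t]]
\]
of $\hat\fd$. The character $\theta$ extends to it by zero. Set $\tilde A_m=\Ind_{\fl_m}^{\hat\fd}\theta$ and $A_m=\Av_!\tilde A_m\in\Whit_2(\cM)$. Here $\Av_!$ is the left adjoint of the forgetful functor from $LG_3$-invariants to $G_3(\cO)$-invariants. It is convolution with the dualizing sheaf of the affine Grassmannian, so it commutes with equivariant functors.

\begin{lem}\label{lem_Am}
The object $A_m$ lies in the heart, and $\rho(A_m)=\V(\fk_m)$.
\end{lem}
\begin{proof}
Let $V=\bigoplus_{d\geq0}V^d$ be the $L\fn^-$-module induced from the trivial module over $\fl_m\cap L\fn^-$, with $\deg\phi^-=1$ and $\deg f=2$. By PBW, $\tilde A_m$ has an increasing filtration by $\hat\fp$-submodules with quotients
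\[
S^d=\Ind_{\fl_m\cap\hat\fp}^{\hat\fp}(V^d\otimes\theta).
\]
As a representation of $G_3(\cO)$, the $L\fn^+$-module induced from $\theta$ is $\C[e_n:n\le-2]\otimes F$. So, as a $\hg_3$-module, $S^d$ is a sum of copies of $\Ind_{\g_3[[t]]}^{\hg_3}(F\otimes V^d)$.

For $d=0$, we have $S^0=\K\otimes F\otimes\V(\fk_m)\otimes\Ind_{\g_3[[t]]}^{L\g_3}\C$. By (F4), $\Av_!S^0$ is its integrable quotient $\K\otimes F\otimes\V(\fk_m)$. It remains to show that $\Av_!S^d=0$ for $d>0$. By (F4) again, this means that
\begin{equation}\label{eq_van}
\Hom_I(F\otimes V^d,L(\Lambda_\epsilon))=0\qquad(\epsilon=0,1),
\end{equation}
where $I$ is now the Iwahori subgroup of $LG_3$.

Let $t^mU_3[[t]]=\Omega_0\subset\Omega_1\subset\cdots$ be the chain of $I$-stable lattices. Each defines a subalgebra $\fn_j=U_1\otimes\Omega_j\oplus f\cdot\det\Omega_j$ of $L\fn^-$. The induced module $V_j=\Ind_{\fn_j}^{L\fn^-}\C$ is a representation of the parahoric subgroup fixing $\Omega_j$. We have surjections $V=V_0\to V_1\to\cdots$ with colimit $\C$. So it suffices to prove the vanishing \eqref{eq_van} with $V^d$ replaced by a graded piece of $\ker(V_j\to V_{j+1})$.

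Let $P$ be the stabilizer of $\Omega_{j+1}$ and $\ell=\Omega_{j+1}/\Omega_j$. The module $\Ind_{\fn_j}^{\fn_{j+1}}\C$ has a PBW basis in two odd elements $\eta_1,\eta_2$ spanning $U_1\otimes\ell$ and one even element $\zeta$. In degree $2a+1$ it is $\ell\oplus\ell$. In degree $2a+2$ it has the basis $\eta_1\eta_2\zeta^a$, $\zeta^{a+1}$. The simple root vector of $P$ sends $\eta_1$ to an element $\eta_1'\in\fn_j$, and $[\eta_1',\eta_2]$ is a nonzero multiple of $\zeta$. So this root vector sends the first basis vector to a nonzero multiple of the second. Thus the piece of degree $2a+2$ is $\ell\otimes(\Omega_{j+1}/t\Omega_{j+1})$.

It follows that each graded piece of $\ker(V_j\to V_{j+1})$ is a finite extension of modules $\ell\otimes E$, with $E$ a representation of $P$. The line bundle on $P/I$ defined by $\ell^{-1}$ has degree $-1$, so it has no cohomology. Since $F$ and $L(\Lambda_\epsilon)$ are $P$-integrable, \eqref{eq_van} follows.
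\end{proof}

\begin{lem}\label{lem_heart}
The functor $\rho$ is an equivalence on hearts. The Virasoro algebra attached to $\g_2$ in Section \ref{sec_invert} acts on $F\otimes\rho(M)$ as the coset Virasoro algebra for $\hg_1$.
\end{lem}
\begin{proof}
A module $M$ is $\hg_3$-integrable if and only if $\rho(M)$ is. At level zero, this means that $\hg_3$ acts trivially. So the heart is the category of modules over the quotient $\overline W$ of $W$ by the ideal generated by these currents.

Grade $B[e^{\pm1/2}]$ by conformal weight minus $h_0/2$. By PBW, the part of $W$ of weight $\le3/2$ consists of $\C$ in weight $0$, the currents $\g_1\oplus\g_3$ in weight $1$, and $U_1\otimes U_3$ in weight $3/2$. The last space vanishes in $\overline W$, since $\g_3$ acts trivially there. Now $\cD\otimes F\otimes\overline W$ is generated by $e^{\pm1/2}$ and $\phi^\pm$, which have weight $\le3/2$. So $\overline W$ is a quotient of $V^\psi_0$. It is nonzero by Lemma \ref{lem_Am}, and $V^\psi_0$ is simple. Hence $\overline W=V^\psi_0$.

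The Virasoro vector attached to $\g_2$ maps to a vector of weight two in $F\otimes V^\psi_0$ that commutes with the original $\hg_1\oplus\hg_3$. By \eqref{eq_F} and the remark after Lemma \ref{lem_Y}, it is a multiple of the coset vector. Both are Virasoro vectors of nonzero central charge, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_whit}]
Fix $M'$ in the heart. For $M$ in the heart, let $Z(M)$ be the fiber of $\Hom(M,M')\to\Hom(\rho M,\rho M')$. It lies in degrees $\geq0$.

By adjunction, $\Hom(A_m,M')=C^\bullet(\fl_m,\g_3;M'\otimes\theta^{-1})$. The colimit over $m$ is the relative cohomology of
\[
\textstyle\bigcap_m\fl_m=\g_3[[t]]\ltimes(\mathrm{Lie}\,H+\phi^+[[t]]).
\]
The second factor has one-dimensional cohomology on $\K\otimes F\otimes\theta^{-1}$, concentrated in degree zero. One sees this by taking cohomology successively for the modes of $e$, $\phi^+$ and $h$. The first factor acts trivially on $\rho M'$, and $H^\bullet(\g[[t]],\g;\C)=\C$. So the colimit is $\rho M'$. This is also $\colim\Hom(\V(\fk_m),\rho M')$, whence $\colim Z(A_m)=0$.

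Suppose that some $Z(M)$ is nonzero, and let $i$ be the least degree that occurs as $M$ varies. Then $H^iZ$ takes surjections to injections and sums to products. By Lemmas \ref{lem_Am} and \ref{lem_heart}, every $M$ is a quotient of a sum of the $A_m$. So $H^iZ(A_m)\ne0$ for some $m$, and this group injects into the colimit, a contradiction.

Thus $\rho$ is an equivalence on bounded objects. It matches the $K_m$-integrable modules with the modules integrable for $K_m\times HN^-(t^{2m}\cO)$, since these classes are generated by $\V(\fk_m)$ and $A_m$. The corresponding equivariant categories are left and right complete, by Section \ref{sec_kernel} and \eqref{eq_complete}. So $\rho$ is an equivalence on each of them, and on their colimit.

Both sides are now colimits of completed derived categories of their hearts. So the remaining assertions can be checked on hearts, as in Lemma \ref{lem_action}. There, equivariance for $L\Gd$ follows from the formula $M=\K\otimes F\otimes\rho(M)$. The assertion about $o_\epsilon$ follows from \eqref{eq_F} and Lemma \ref{lem_heart}.
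\end{proof}

Exchanging the indices $1$ and $2$, we also get $\Whit_1(\cM)\simeq\KM_{1/\psi}$ as $LG_2$-categories.

\subsection{Invertibility}

\begin{prop}\label{prop_KM}
The pair $(o_0,o_1)$ induces equivalences
\[
\cM_{LG_1,w}\simeq\KM_{\psi^{-1}+1}^{\oplus2},\qquad \cM_{LG_2,w}\simeq\KM_{\psi+1}^{\oplus2}.
\]
\end{prop}
\begin{proof}
By (F3), we have an $LG_2$-equivariant functor $\cM_{LG_1,w}\to\KM_{\psi^{-1}+1}^{\oplus2}$. By Theorem \ref{thm_whit}, its Whittaker model is $(\beta_0,\beta_1)$. This is an equivalence by Theorem \ref{thm_coset}.

Applying $\Pi$ in the second and third factors simultaneously is an automorphism of $\hat\fd$. It commutes with $LG_1$, exchanges $o_0$ with $o_1$, and exchanges the two Whittaker models. So our functor is also an equivalence on $\Whit'$. Theorem \ref{thm_detect}(2) gives the first assertion, and the second is symmetric.
\end{proof}

Call an object $\cQ$ of one of our 2-categories a \emph{generator} if $\Hom(\cQ,-)$ detects equivalences and commutes with colimits and with tensoring by categories. By the Barr--Beck--Lurie theorem, the 2-category is then that of right modules over $\End(\cQ)$.

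\begin{proof}[Proof of Main Theorem B]
Let $\Gamma=LG_1/Z\subset L\Gd$. With the integral twists understood, set
\[
\cQ=\KM_{-\psi^{-1}-1}\in LG\Cat_{-1/\psi},\qquad \check\cQ=\Ind_\Gamma^{L\Gd}\KM_{\psi+1}\in L\Gd\Cat_\psi.
\]
Both are generators, by (F3) and Theorem \ref{thm_detect}(1). Since $\Gamma$ has index two, induction from $\Gamma$ agrees with coinduction.

In $\mathrm{SO}_4$, the element $-1\in G_1$ equals $-1\in G_3$, which acts on $L(\Lambda_\epsilon)$ by $(-1)^\epsilon$. So $o_0$ is $\Gamma$-equivariant. Moreover, $\cM_{\Gamma,w}$ is the summand of $\cM_{LG_1,w}$ on which $Z$ acts trivially. The functor $o_1$ vanishes on this summand, and $o_0$ vanishes on the other one. Finally, $\Pi\in L\Gd$ exchanges $o_0$ and $o_1$. Proposition \ref{prop_KM} therefore says that $o_0$ induces equivalences
\begin{equation}\label{eq_two}
\cM_{\Gamma,w}\simeq\KM_{\psi^{-1}+1},\qquad \LL(\cQ)=\cM_{LG_2,w}\simeq\check\cQ.
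\end{equation}

The right adjoint of $\LL$ is $\LL^R=\Hom_{L\Gd}(\cM,-)$. By (F3),
\[
\LL^R(\check\cQ)=\Hom_\Gamma(\cM,\KM_{\psi+1})=\mathrm{Fun}(\cM_{\Gamma,w},\Vect).
\]
The unit $\cQ\to\LL^R\LL(\cQ)$ sends $x$ to the contraction of $o_0$ with $x$ in the second factor. So it is the dual of the first equivalence in \eqref{eq_two}, and is itself an equivalence. Hence $\LL$ induces an equivalence $\End(\cQ)\simeq\End(\check\cQ)$. Since $\LL$ commutes with colimits and tensor products, it is base change along this monoidal equivalence. So $\LL$ is an equivalence.

We turn to \eqref{eq_comp}. First,
\[
\Whit(\LL C)=\Whit_1(\cM)\otimes_{LG}C=\KM_{1/\psi}\otimes_{LG}C=\KM(C).
\]
Next, the functor $\Whit$ is corepresented by the category $\cH_\theta$ of Whittaker D-modules on $LG$. By Theorem \ref{thm_whit}, $\LL(\cH_\theta)\simeq\Whit_2(\cM)\simeq\KM_\psi$. Hence
\[
\KM(\LL C)=\Hom(\LL\cH_\theta,\LL C)=\Whit(C).
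\]

For the spherical objects we use the algebra \eqref{eq_A}. It is a simple vertex superalgebra for every irrational $\psi$ by \cite[Main Theorem B]{Mo}. By simplicity, the invariant form on its weight one space is nondegenerate, so that space is $\fd$. Thus $A_\psi$ is an object of $\cM^{\Gd(\cO)\times G_2(\cO)}$. It defines an $LG_2$-equivariant functor
\[
\phi:D(\mathrm{Gr}_G)\to\cM^{\Gd(\cO)}
\]
from twisted D-modules on the affine Grassmannian.

Put $\KL_c=(\KM_c)^{G(\cO)}$. For irrational $c$, this category is semisimple, with simple objects $V^c_\lambda$. The source of $\KM(\phi)$ is the dual of $\KL_{\psi^{-1}+1}$. By \eqref{eq_two}, its target is $\check\cQ^{\Gd(\cO)}=\KL_{\psi+1}$, where $o_0$ gives the even weights and $o_1$ the odd ones. The kernel of $\KM(\phi)$ is
\[
(o_0\oplus o_1)(A_\psi)=\bigoplus_{\lambda\geq0}V_\lambda^{\psi+1}\otimes V_\lambda^{\psi^{-1}+1}.
\]
So $\KM(\phi)$ is an equivalence, and so is $\phi$ by Theorem \ref{thm_detect}(1). Therefore $(\LL C)^{\Gd(\cO)}=D(\mathrm{Gr}_G)\otimes_{LG}C=C^{G(\cO)}$.
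\end{proof}

The conditions \eqref{eq_comp} are symmetric. So $\LL$ and its inverse prove Main Theorem A.

\subsection{Applications}
In this subsection $G$ is either $\mathrm{SL}_2$ or $\mathrm{PGL}_2$, and $c$ is irrational. The monoidal category $\mathrm{HC}_c(G)=\End_{LG}(\KM_c)$ is that of affine Harish-Chandra bimodules. The monoidal category $\mathcal I_c(G)=\End_{LG}(\cH_\theta)$ is that of bi-Whittaker D-modules on $LG$. By \eqref{eq_comp} and the Yoneda lemma, $\LL$ exchanges the objects $\KM$ and $\cH_\theta$. This proves \cite[Conjecture 3.17]{Ga1} in rank one:

\begin{cor}\label{cor_HC}
There is a monoidal equivalence $\mathrm{HC}_c(G)\simeq\mathcal I_{-1/c}(\Gd)$.
\end{cor}

\begin{cor}
The Whittaker model identifies $LG\Cat_c$ with the 2-category of right $\mathcal I_c(G)$-modules. The category $\cW_c$ of Virasoro modules of central charge $13-6c-6c^{-1}$ is an invertible bimodule between $\mathcal I_{-1/c}(\Gd)$ and $\mathcal I_c(G)$.
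\end{cor}
\begin{proof}
For $\mathrm{SL}_2$, the object $\KM_c$ is a generator by Theorem \ref{thm_detect}. For $\mathrm{PGL}_2$, we have $\KM(C)=\Hom_\Gamma(\KM_c,C)^{\Z/2\Z}$, so the same holds by (F2). By Main Theorem A, $\cH_\theta$ is then a generator for both groups. This is the first assertion. The category $\cW_c=\Hom(\cH_\theta,\KM_c)$ of morphisms between two generators is an invertible bimodule. Now apply Corollary \ref{cor_HC}.
\end{proof}

\section*{Appendix}
We prove Proposition \ref{prop_types}. The types below are the geometric analogues of the tame types of $p$-adic groups \cite{Yu}. The reduction to them follows the method of \cite{Ya}.

For $x\in\Q$, grade $L\g$ by $\deg e_n=n+x$, $\deg h_n=n$ and $\deg f_n=n-x$. A \emph{type} over $\kk$ is an $L\Gd$-conjugate of one of the following pairs $(Q,\tau)$, where $\tau$ is a character of $\mathrm{Lie}\,Q$.
\begin{enumerate}
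\item[(a)] $Q=I$, and $\tau$ is any character.
\item[(b)] $x=\frac14$, $r\in\Z_{>0}$, $\ft=\kk((t))h$ and $Q=TK^+$.
\item[(c)] $x=\frac12$, $r\in\frac12+\Z_{\geq0}$, $\ft=\kk((t))(e+atf)$ with $a\neq0$, and $Q=K^+$.
\end{enumerate}
In (b) and (c), $K^+$ has Lie algebra $\fk^+=\ft_{>0}\oplus\ft^\perp_{>r/2}$. On $\fk^+$ we require $\tau(y)=\mathrm{Res}\,\mathrm{tr}(\xi y)\,dt/t$, for some $\xi\in\ft$ whose lowest term has degree $-r$. Note that $\ft^\perp_{r/2}=0$.

For any pair $(Q,\tau)$, set $M_\tau=\Ind_{\mathrm{Lie}\,Q}^{\hg}\tau$. Let $d(Q,\tau)$ be the cohomological dimension of $\Hom(M_\tau,-)$ on the heart of $(\KM_c)^{Q,\tau}$.

\begin{alem}\label{lem_reduce}
If $C^{K_m}\neq0$, then $C^{Q,\tau}\neq0$ for some type over some $\kk$. If $d(Q,\tau)$ is bounded over all types, then $d(K_m,0)$ is finite.
\end{alem}
\begin{proof}
Consider the following moves on a pair $(K,\tau)$ with $K$ pro-unipotent.
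\begin{enumerate}
\item[(i)] Conjugate the pair, or restrict it to an open subgroup.
\item[(ii)] If $K'/K$ is a vector group or $\mathbb G_m$ and $\tau$ extends to $K'$, pass to an extension $(K',\tau')$ over a larger field.
\item[(iii)] Pass from $(K_1,0)$ to $(I^0,0)$.
\end{enumerate}
Each move preserves nonvanishing of the invariants, for some choice of $\tau'$ in (ii). Also, $d$ before the move exceeds its supremum after the move by at most a constant depending only on the relative dimension. For (i), this is the Koszul resolution. For (ii), it follows from (F5). Indeed, $\Hom(M_\tau,M)$ is a complex of $\mathrm{Sym}(\fk'/\fk)$-modules whose fiber at $\tau'$ is $\Hom(M_{\tau'},\Av_{K',\tau'}M)$.

For (iii), we use that the delta sheaf of $G$ is a summand of the Springer sheaf (compare \cite{BGO}). So any $y\in C^{K_1}$ is a summand of the de Rham cohomology of the family $\Av_{gI^0g^{-1}}y$ over $g\in P_1/I$, and (F5) applies. For the bound, note that if $y'$ is $I^0$-equivariant, then $e_0$ is locally nilpotent on the cohomology of $\Hom(\V(\fk_1),y')$. So the top degree of this complex is at most that of $\Hom(\V(\iw^0),y')$.

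It remains to reach a type in a bounded number of moves. From $(K_1,0)$, moves (iii) and (ii) lead to type (a). From $(K_{m+1},0)$ with $m\geq1$, extend to $K_m$, conjugate by $G$ so that $\tau(e_m)=0$, and restrict to $t^m\iw$. If $\tau(h_m)\ne0$, put $x=\frac14$ and $r=m$. Otherwise, extend to $t^{m-1}\iw^0$. If $\tau(e_{m-1})\tau(f_m)\neq0$, put $x=\frac12$ and $r=m-\frac12$. If this product vanishes, then $\tau$ is trivial on $\fk_m$ or on $\fk'_m$, and we continue by induction on $m$.

In the two remaining cases, we have a character of $L\g_{\geq r}$ given by a regular semisimple element of degree $-r$. Let $\ft$ be its centralizer. Extend the character to $L\g_{>r/2}$, where it is given by some $\xi$ with the same lowest term. By successive approximation, conjugate $\xi$ into $\ft$ under $\exp(L\g_{>0})$. Then extend to $K^+$ and to $Q$.
\end{proof}

\begin{alem}\label{lem_dim}
Every type has $d(Q,\tau)\le1$.
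\end{alem}
\begin{proof}
In case (a), a weight is integral for at most one positive real root, because $c$ is irrational. By \cite{KK}, every simple highest weight module then has a resolution by at most two dual Verma modules. These are acyclic for $\iw^0$, and every module in the heart is built from such simple modules by extensions and filtered colimits.

In cases (b) and (c), it suffices to show that $H^{>0}(\fk^+,M\otimes\tau^{-1})=0$ for every quotient $M$ of $\Ind_{\fk^+}^{\hg}\tau$. Extend $\tau$ by zero to $\ft_{\le0}$. Give weight $s$ to $y-\tau(y)$ for $y\in\ft_s$, and weight $s-r/2$ to $\ft^\perp_s$. This defines a filtration on $M$ and on its cochain complex. All weights that occur are $\le0$, so the spectral sequence converges.

On $\mathrm{gr}\,M$, the space $\ft^\perp$ acts as a Heisenberg algebra, with the nondegenerate form given by the lowest term of $\xi$. The central extension $\hat\ft$ acts and normalizes it. So $\mathrm{gr}\,M$ is the Fock module of $\ft^\perp$ tensored with a $\hat\ft$-module. The Fock module has level $-2$ for $\hat\ft$, so the second factor has level $c\neq0$. Hence the first factor is cofree over $\ft^\perp_{>r/2}$ and the second is cofree over $\ft_{>0}$. The Hochschild--Serre spectral sequence gives the vanishing.
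\end{proof}

\begin{alem}\label{lem_support}
For each type, we can choose $\tau$, without changing the character sheaf, so that $\Hom(M_\tau,gM_\tau)=0$ for all geometric points $g\notin QZ$.
\end{alem}
\begin{proof}
Consider (b) and (c), and suppose that the $\Hom$ is nonzero. By (F1), the set $\xi+(\fk^+)^\perp$ meets its conjugate by $g$. Here $(\fk^+)^\perp=\ft_{\geq0}\oplus\ft^\perp_{\geq-r/2}$. By successive approximation, every element of this set is $K^+$-conjugate into $\xi+\ft_{\geq0}$. After changing $g$ within $K^+gK^+$, it therefore conjugates one element of $\xi+\ft_{\geq0}$ to another. So $g$ centralizes $\ft$. In case (c), the points of this centralizer lie in $ZK^+$. In case (b), we get $g\in Qt^{nh}Q$. The two characters of $T$ then differ by $\pm2n(c-2)$, so $n=0$ by (F1).

In case (a), $M_\tau$ is a Verma module. Let $\Lambda$ be its highest weight for the extended Cartan subalgebra, with the grading given by the Sugawara operator. After adding a multiple of $\alpha$, we may assume that no reflection fixes $\Lambda$ under the dot action. By the Bruhat decomposition, we may take $g=w\neq1$ in the affine Weyl group. Translations are excluded by monodromy, as above. So $w$ is a reflection.

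Let $\Delta^+$ be the set of positive affine roots. By PBW, the weights of $H^\bullet(\iw^0,wM_\tau)$ have the form $w\cdot\Lambda-\nu$, where $\nu$ is a sum of roots in $\Delta^+\cap w\Delta^+$. The Sugawara operator acts naturally on all smooth modules, so only the weight $\Lambda$ contributes to $\Hom(M_\tau,wM_\tau)$. But $\nu=w\cdot\Lambda-\Lambda$ is nonzero and satisfies $w\nu=-\nu$. This is impossible, since both $\nu$ and $w\nu$ are sums of positive roots.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_types}]
Part (1) follows from Lemmas \ref{lem_reduce} and \ref{lem_dim}.

For (2), let $\mathcal J\subset\cH$ be the subcategory generated by the images in question. It is a two-sided ideal, so it acts by zero on $\cH/\mathcal J$. For a type $(Q,\tau)$, the functional $\Hom(M_\tau,-)$ defines an equivariant functor of matrix coefficients $\KM_c\to\cH$ over $\kk$. The image of $M_\tau$ is a $(Q,\tau)$-equivariant D-module whose $!$-fibers are, up to shift, the complexes $\Hom(M_\tau,gM_\tau)$. By Lemma \ref{lem_support} and (F5), it is supported on $QZ$. Its fiber at $1$ is nonzero. So the character sheaf $\tau$ on $Q$ is a direct summand of a shift of it, and lies in $\mathcal J\otimes\kk$.

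Hence $(\cH/\mathcal J)^{Q,\tau}=0$ for every type. By Lemma \ref{lem_reduce} and (F1), $\cH/\mathcal J=0$.
\end{proof}

\end{document}
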